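\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\sech}{\operatorname{sech}}
\begin{document}

\title[Planar domain walls]{Asymptotic stability of planar domain walls for the undamped Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the domain wall $(\sech x_1,0,\tanh x_1)$ is an asymptotically stable solution of
\begin{equation*}
\partial_tm=m\times(\Delta m+m_3e_3)\ \text{ on }\ \R\times\R^3.
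\end{equation*}
Perturbations that are small in $H^4$, together with one angular derivative, give global solutions. These scatter to the sum of a two-dimensional wave on the wall and a three-dimensional spin wave.
\end{abstract}
\maketitle

\section{Introduction}

We study the initial-value problem for the Landau--Lifshitz equation of a uniaxial ferromagnet,
\begin{equation}\label{LL}
\begin{cases}
&\partial_tm=m\times(\Delta m+m_3e_3)\ \text{ on }\ \R\times\R^3;\\
&m(0)=m_0,
\end{cases}
\end{equation}
where $m=(m_1,m_2,m_3)$ takes values in $\mathbb{S}^2$ and $e_1,e_2,e_3$ is the standard basis. This is the Hamiltonian flow of the energy $\frac12\int(|\nabla m|^2+1-m_3^2)$, with no damping. We write $x=(x_1,y)$, $y=(x_2,x_3)$, and
\begin{equation*}
S=\sech x_1,\qquad T=\tanh x_1,\qquad M=(S,0,T),\qquad M^\perp=(T,0,-S).
\end{equation*}
The static solution $M$, which joins the ground states $\pm e_3$, is the planar domain wall of Landau and Lifshitz \cite{LL}. Our purpose is to prove its asymptotic stability.

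Let $\Omega=x_2\partial_3-x_3\partial_2$. For functions on $\R^3$, or on the plane $\R^2_y$, let $\cH^\sigma$ be the Hilbert space with norm
\begin{equation*}
\|h\|_{\cH^\sigma}^2=\|h\|_{H^\sigma}^2+\|\Omega h\|_{H^\sigma}^2.
\end{equation*}
Let $\mathcal{M}^\sigma(\epsilon)$ be the set of maps $m:\R^3\to\mathbb{S}^2$ with $\|m-M\|_{\cH^\sigma}<\epsilon$. We describe maps close to $M$ by the complex function
\begin{equation}\label{zdef}
z[m]=\frac{m\cdot(M^\perp+ie_2)}{1+m\cdot M}.
\end{equation}
In this coordinate the solutions of the linearized equation are
\begin{equation*}
S\,e^{it\Delta_y}f+B\,e^{it(\Delta-1)}v,\qquad B=(T-\partial_1)(1-\partial_1)^{-1},
\end{equation*}
with $f=f(y)$ and $v=v(x)$. The first term is a gapless wave bound to the wall (see \cite{Wi}, \cite{KoNi}). The second is a spin wave that crosses the wall. Our main result says that these waves describe all small perturbations of $M$ for large times.

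\begin{theorem}\label{Main1}
Assume $\sigma\geq4$ is an integer. There are $\epsilon,C>0$ with the following properties.

(a) For any $m_0\in\mathcal{M}^\sigma(\epsilon)$ there is a unique solution $m$ of \eqref{LL} with $m-M\in C(\R:\cH^\sigma)$. Any two such solutions satisfy
\begin{equation*}
\sup_{t\in\R}\|m(t)-m'(t)\|_{\cH^\sigma}\leq C\|m_0-m_0'\|_{\cH^\sigma}.
\end{equation*}

(b) There are $f_\pm\in\cH^\sigma(\R^2)$ and $v_\pm\in\cH^\sigma(\R^3)$ such that
\begin{equation*}
\lim_{t\to\pm\infty}\big\|z[m(t)]-S\,e^{it\Delta_y}f_\pm-B\,e^{it(\Delta-1)}v_\pm\big\|_{\cH^\sigma}=0.
\end{equation*}
In particular, $\|m(t)-M\|_{L^\infty}\to0$ as $|t|\to\infty$.

(c) Each of the two maps $m_0\mapsto(f_\pm,v_\pm)$ is bi-Lipschitz from $\mathcal{M}^\sigma(\epsilon)$ onto a neighborhood of the origin in $\cH^\sigma(\R^2)\times\cH^\sigma(\R^3)$.
\end{theorem}

The theorem covers all small, smooth, localized perturbations, without any symmetry, and it requires no weight in $x_1$. By the symmetries of \eqref{LL} it also applies to the walls obtained from $M$ by Euclidean motions of $x$ and by rotations of $m$ about $e_3$. The angular derivative is needed for one quadratic interaction only (Lemma \ref{threshold}). We do not know whether it can be dropped. We have not tried to lower $\sigma$, and we do not treat walls in $\R^2$.

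With Gilbert damping, the stability of domain walls has been proved in several models; see \cite{CaLa} and \cite{CoIg} for nanowires, and \cite{Ca} for a three-dimensional model. Without damping, the asymptotic stability theorems known to us are one-dimensional. Bahri \cite{Ba} treated the dark solitons of the easy-plane equation. The closest results concern walls on the line with a Dzyaloshinskii--Moriya term: Ibrahim, Melcher, and Shimizu \cite{IbMeSh} proved local decay of symmetric perturbations, and Li, Wang, and Zhao \cite{LiWaZh} proved convergence to a modulated wall with modified scattering. In higher dimensions, planar kinks have been studied for the semilinear $\phi^4$ equation, see \cite{Cu} and \cite{Phi}. For \eqref{LL} the energy is supercritical, and to our knowledge even the global regularity of solutions near $M$ was open.

The proof has to overcome two difficulties. The first is a threshold resonance: the linearized operator annihilates $S$, and it also has the bounded generalized eigenfunction $T$ at the bottom of the spin wave spectrum. As a result, spin waves are not square integrable in time near the wall, while the product of two wall waves is no better than $L^2_{t,y}$ by the Strichartz estimates. An algebraic cancellation leaves a single interaction of this kind, in which two wall waves combine into one spin wave. It is resonant, and we control it with a convolution inequality on the resonant set (Lemmas \ref{geom} and \ref{trilinear}). This inequality is of Loomis--Whitney type, as in \cite{BHHT}. The use of angular regularity in such problems follows, for example, \cite{GLNW}.

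The second difficulty is the loss of derivatives. In a stereographic coordinate the nonlinearity is of first order, as in \cite{IoKe}; this coordinate was combined with the frame of the wall in \cite{IbMeSh}. We recover the derivative by local smoothing \cite{KPV}. For this we use a construction of Ionescu and Kenig \cite{IoKe}: the solution space is the sum of a space of superpositions of free waves and of spaces generated by sources that are integrable along one spatial direction. The accompanying maximal function estimate fails globally in time for two-dimensional waves (see \cite{BIKT} and \cite{Be} for two remedies in the case of Schr\"odinger maps). We therefore allow time-dependent weights in the smoothing estimate, and generate them from the solution by an interaction identity of the kind used by Planchon and Vega \cite{PlVe} and by Ifrim and Tataru \cite{IfTa}.

Section \ref{reduc} reduces Theorem \ref{Main1} to Theorem \ref{Main2}, which concerns a system for the two kinds of waves. Section \ref{notation} introduces the function spaces and proves the basic inequalities. Section \ref{estim} contains the estimates for the terms of the system, and section \ref{proof} the fixed-point argument.

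\section{Preliminary reductions}\label{reduc}

We first prove uniqueness. Let $m,m'$ be solutions with the same data such that $m-M$ and $m'-M$ are continuous in $H^4$ on a compact time interval. The difference $q=m'-m$ satisfies
\begin{equation*}
\partial_tq=m'\times\Delta q+q\times\Delta m+R,\qquad \|R\|_{H^1}\leq C\|q\|_{H^1}.
\end{equation*}
Pairing with $q-\Delta q$ gives
\begin{equation*}
\frac12\frac{d}{dt}\|q\|_{H^1}^2=\sum_{j=1}^3\int\big[(q\times\partial_j\Delta m)\cdot\partial_jq-(\partial_jm'\times\partial_jq)\cdot q\big]dx+\langle R,q\rangle_{H^1}.
\end{equation*}
Since $\nabla m'$ is bounded in $L^\infty$ and $\nabla\Delta m$ is bounded in $L^3+L^\infty$, the right-hand side is $O(\|q\|_{H^1}^2)$. Hence $q\equiv0$.

We turn to the equation for $z=z[m]$. The inverse of \eqref{zdef} is
\begin{equation*}
m-M=\frac{2}{1+|z|^2}\big(\operatorname{Re}z\,M^\perp+\operatorname{Im}z\,e_2-|z|^2M\big).
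\end{equation*}
The space $\cH^\sigma$ is a Banach algebra. It is also stable under multiplication by the class $C_b^\infty$ of smooth functions of $x_1$ that are bounded with all their derivatives. Thus $m\mapsto z[m]$ is bi-Lipschitz from $\mathcal{M}^\sigma(\epsilon)$ onto a neighborhood of $0$ in $\cH^\sigma$, if $\epsilon$ is small.

Let $n\in\mathbb{S}^2$ be the vector of components of $m$ in the frame $(M^\perp,e_2,M)$, so that $z=(n_1+in_2)/(1+n_3)$. In this frame $\partial_1$ becomes $\partial_1-S\,e_2\times$, and $e_3$ becomes $(-S,0,T)$. In the coordinate $z$, the operation $n\times$ is multiplication by $i$ and the vector field $e_2\times n$ is $(1+z^2)/2$. The tangential part of $(-S,0,T)$ is $-Tz-S(1-z^2)/2$. With $p=\partial_1z-S(1+z^2)/2$, equation \eqref{LL} is therefore equivalent to
\begin{equation*}
\begin{split}
i\partial_tz+\partial_1p-Szp+\Delta_yz&-\frac{2\overline z}{1+|z|^2}\big(p^2+(\partial_2z)^2+(\partial_3z)^2\big)\\
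&=\frac{T(1-|z|^2)-S(z+\overline z)}{1+|z|^2}\Big(Tz+\frac S2(1-z^2)\Big).
\end{split}
\end{equation*}
Using $S'=-ST$ and $S^2+T^2=1$, this simplifies to
\begin{equation}\label{zeq}
(i\partial_t-H)z=\cQ(z)+\cC(z),\qquad H=-\Delta+1-2S^2,
\end{equation}
where
\begin{equation}\label{QC}
\begin{split}
\cQ(z)&=2Sz(\partial_1z-Tz)-2S\overline z(\partial_1z+Tz),\\
\cC(z)&=\frac{2\overline z\sum_{j=1}^3(\partial_jz)^2-2(1-2S^2)|z|^2z-|z|^2\cQ(z)}{1+|z|^2}.
\end{split}
\end{equation}

We diagonalize $H$ by the classical Darboux factorization. The operator $K=(1-\partial_1)^{-1}$ is a convolution in $x_1$ with an integrable kernel, and
\begin{equation}\label{Bform}
B=1+(T-1)K,\qquad B^*=1+K^*(T-1).
\end{equation}

\begin{lemma}\label{diag}
The map $(f,v)\mapsto z=Sf+Bv$ is an isomorphism from $\cH^\sigma(\R^2)\times\cH^\sigma(\R^3)$ onto $\cH^\sigma(\R^3)$, with inverse $f=\frac12\int Sz\,dx_1$, $v=B^*z$. Moreover, $Hz=-S\Delta_yf+B(1-\Delta)v$.
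\end{lemma}

\begin{proof}[Proof of Lemma \ref{diag}]
Let $D=\partial_1+T$. Then $B=D^*K$, $D^*D=-\partial_1^2+1-2S^2$, and $DD^*=1-\partial_1^2$. It follows that $B^*B=1$ and $HB=B(1-\Delta)$. The range of the isometry $B$ in $L^2(\R)$ is the orthogonal complement of $\ker D=\mathbb{C}S$, and $\int S^2dx_1=2$. The bounds in $\cH^\sigma$ follow from \eqref{Bform}.
\end{proof}

Let $z=Sf+u$ with $u=Bv$. Then
\begin{equation*}
\begin{split}
\cQ(z)&=-4S^3Tf^2+\cQ_1(f,u)+\cQ(u),\\
\cQ_1(f,u)&=2S^2f(\partial_1u-3Tu)-2S^2\overline f(\partial_1u+Tu).
\end{split}
\end{equation*}
Two terms vanish when we integrate against $S$. Indeed, $S^4T$ is odd, and $S^3(\partial_1u-3Tu)=\partial_1(S^3u)$. We also have $\int S^3(\partial_1u+Tu)\,dx_1=4\int S^3Tu\,dx_1$. Let $\phi=B^*(S^3T)$, which is a real Schwartz function of $x_1$. Then \eqref{zeq} is equivalent to
\begin{equation}\label{sys}
\begin{cases}
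&(i\partial_t+\Delta_y)f=-4\overline f\int\phi v\,dx_1+\frac12\int S\,[\cQ(u)+\cC(z)]\,dx_1;\\
&(i\partial_t+\Delta-1)v=-4\phi f^2+B^*[\cQ_1(f,u)+\cQ(u)+\cC(z)].
\end{cases}
\end{equation}
The two terms containing $\phi$ form the resonant interaction mentioned in the introduction. There is no further cancellation at the threshold, since $\int\phi=\int S^3T^2>0$.

A free Schr\"odinger wave with data in $H^2$ tends to zero in $L^\infty$, by the dispersive estimate and density. Also, $B$ is bounded on $L^\infty$. Theorem \ref{Main1} is therefore a consequence of Lemma \ref{diag} and the following result, in which $\mathbf{H}=\cH^\sigma(\R^2)\times\cH^\sigma(\R^3)$ and $W(t)(f,v)=(e^{it\Delta_y}f,e^{it(\Delta-1)}v)$.

\begin{theorem}\label{Main2}
Assume $\sigma\geq4$ is an integer and $\epsilon>0$ is sufficiently small.

(a) For any $\mathbf{w}_0\in\mathbf{H}$ with $\|\mathbf{w}_0\|_{\mathbf{H}}<\epsilon$ there is a solution $\mathbf{w}=(f,v)\in C(\R:\mathbf{H})$ of \eqref{sys} with $\mathbf{w}(0)=\mathbf{w}_0$. The map $\mathbf{w}_0\mapsto\mathbf{w}$ is Lipschitz with values in $L^\infty(\R:\mathbf{H})$, and it sends $0$ to $0$.

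(b) The limits $\mathbf{w}_\pm=\lim_{t\to\pm\infty}W(-t)\mathbf{w}(t)$ exist in $\mathbf{H}$.

(c) The maps $\mathbf{w}_0\mapsto\mathbf{w}_\pm$ are bi-Lipschitz, and the image of any ball centered at $0$ is a neighborhood of $0$.
\end{theorem}

\section{Notation and preliminary lemmas}\label{notation}

We work simultaneously on $\R^2_y$, where we set $\cA=\Delta_y$, and on $\R^3$, where we set $\cA=\Delta-1$. In both cases
\begin{equation*}
W(t)=e^{it\cA},\qquad \cI F(t)=-i\int_0^tW(t-s)F(s)\,ds.
\end{equation*}
The letters $\kappa,\lambda,\mu,\nu$ denote numbers in $2^{\mathbb{Z}}$, unless stated otherwise. Fix an even function $\chi\in C_0^\infty([-2,2])$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. Let $P^j_{\leq\lambda}$ be the multiplier $\chi(\xi_j/\lambda)$, and $P^j_\lambda=P^j_{\leq\lambda}-P^j_{\leq\lambda/2}$. A function is \emph{localized at} $(j,\lambda)$ if its Fourier support lies in $\{\lambda/4\leq|\xi_j|\leq4\lambda\}$.

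The \emph{modulation} is $\tau+|\xi|^2$ on $\R\times\R^2$ and $\tau+|\xi|^2+1$ on $\R\times\R^3$. The multipliers $Q_{\leq\lambda}$, $Q_\lambda$, and $Q_{>\lambda}=1-Q_{\leq\lambda}$ are defined in the same way as above, in terms of the modulation. On $\R\times\R^2$ we also use the multipliers $\tQ_{\leq\lambda},\tQ_\lambda,\tQ_{>\lambda}$ associated with $\tau+|\xi|^2+1$, which measures the distance to the threshold.

A $U^p$ atom is a function $\sum_I\mathbf{1}_I(t)W(t)h_I$, where the intervals $I$ are right-open and form a finite partition of $\R$, and $\sum_I\|h_I\|_{L^2}^p\leq1$. Let $U^p$ be the corresponding atomic space. Let $V^2$ be the space of right-continuous functions $w:\R\to L^2$ such that $W(-t)w(t)$ is bounded and has finite $2$-variation, with the sum of these two quantities as the norm. We use the following facts from \cite[Section 2]{HHK} and \cite[Appendix B]{KoTa}. They also hold with $\cH^0$ in place of $L^2$.

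\begin{itemize}
\item[(U1)] $U^2\hookrightarrow V^2\hookrightarrow U^p$ for $p>2$. If $w\in V^2$, then $W(-t)w(t)$ has one-sided limits at every point of $[-\infty,\infty]$.
\item[(U2)] If $F\in L^1_{loc}L^2$, then $\|\cI F\|_{U^2}\lesssim\sup|\iint F\overline h|$, where $h$ ranges over the functions in the unit ball of $V^2$ with compact support in time. The same holds with $U^2$ and $V^2$ exchanged.
\item[(U3)] $Q_{\leq\lambda}$ is uniformly bounded on $U^2$, and $\|Q_{>\lambda}w\|_{L^2}\lesssim\lambda^{-1/2}\|w\|_{V^2}$. If $w\in L^2_{t,x}$ has modulation at most $2\lambda$ in absolute value, then $\|w\|_{U^2}\lesssim\lambda^{1/2}\|w\|_{L^2}$.
\item[(U4)] A linear functional with norm at most $1$ on $U^4$ and at most $\delta\leq1/2$ on $U^2$ has norm $\lesssim\delta|\log\delta|$ on $V^2$.
\end{itemize}

We now define the weights for the smoothing estimate. If $w=W(t)h+\cI F$ with $h\in L^2$ and $F\in L^1_{loc}L^2$, let
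\begin{equation*}
\cE(w)=\|w\|_{L^\infty L^2}^2+\sup_c\iint|F(t,x)|\,|w(t,x+c)|\,dxdt,
\end{equation*}
where $c$ ranges over all spatial translations. Convolution in space with a measure $k$ increases $\cE$ by a factor of at most $\|k\|_1^2$. For a measurable function $\beta:\R^2\to[0,\infty)$, let $[\beta]_\lambda\in[0,\infty]$ be the best constant in the inequality
\begin{equation}\label{weight}
\lambda\iint\beta(t,x_j)|w(t,x)|^2\,dxdt\leq[\beta]_\lambda\,\cE(w).
\end{equation}
Here \eqref{weight} is required in both dimensions, for all $j$, and for all $w$ localized at $(j,\lambda)$ with $\cE(w)<\infty$. The quantity $[\beta]_\lambda$ is monotone and countably subadditive. It is invariant under translations of the second variable, so $[\,|k|*\beta]_\lambda\leq\|k\|_1[\beta]_\lambda$ for convolutions in that variable. We write $\rho^l[u](t,r)$ for the integral of $|u(t,\cdot)|^2$ over the hyperplane $\{x_l=r\}$.

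\begin{lemma}\label{weights}
(a) If $\beta$ does not depend on $t$, then $[\beta]_\lambda\lesssim\|\beta\|_{L^1(\R)}$.

(b) If $u$ has Fourier support in $\{|\xi_l|\leq\lambda/16\}$, in either dimension, then $[\rho^l[u]]_\lambda\lesssim\cE(u)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{weights}]
We begin with (b). Let $w$ be as in \eqref{weight} and $F=(i\partial_t+\cA)w$. After splitting $w$ by a convolution, we may assume that $\xi_j$ has a fixed sign on its Fourier support, say $\xi_j>0$. We regard $w$ as a function of $t$ and $r=x_j$ with values in $L^2$ of the other variables. For $a,b\in\R$ let
\begin{equation*}
\rho_w^{a,b}(t,r)=\langle w(t,r+a),w(t,r+b)\rangle,\qquad J_w^{a,b}=-i(\partial_a-\partial_b)\rho_w^{a,b}.
\end{equation*}
These functions are smooth and integrable in $r$. Since the flow in the other variables is unitary,
\begin{equation}\label{cont}
\partial_t\rho_w^{a,b}+\partial_rJ_w^{a,b}=-i\langle F(r+a),w(r+b)\rangle+i\langle w(r+a),F(r+b)\rangle.
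\end{equation}
The right-hand side has $L^1_{t,r}$ norm at most $2\cE(w)$. We define $\rho_u^{a,b}$ and $J_u^{a,b}$ in the same way, with $r=x_l$.

If $\xi,\xi'\in[\lambda/4,4\lambda]$ and $|\eta|,|\eta'|\leq\lambda/16$, then $\xi+\xi'-\eta-\eta'\geq3\lambda/8$. By scaling, there is a Schwartz function $k$ on $\R^4$, with $L^1$ norm independent of $\lambda$, such that
\begin{equation}\label{symbol}
\int_{\R^4}k(a,b,a',b')\,e^{i(a\xi-b\xi'+a'\eta-b'\eta')}=\frac{\lambda}{\xi+\xi'-\eta-\eta'}
\end{equation}
for all these frequencies. Let
\begin{equation*}
I(t)=\int_{\R^4}k(a,b,a',b')\iint_{r>r'}\rho_w^{a,b}(t,r)\,\rho_u^{a',b'}(t,r')\,drdr'.
\end{equation*}
Then $|I(t)|\lesssim\cE(w)\cE(u)$. By \eqref{cont},
\begin{equation*}
I'(t)=\int_{\R^4}k\int_\R\big(J_w^{a,b}\rho_u^{a',b'}-\rho_w^{a,b}J_u^{a',b'}\big)\,dr+R(t),
\end{equation*}
with $\|R\|_{L^1}\lesssim\cE(w)\cE(u)$. On the Fourier side, $J_w$ is obtained from $\rho_w$ by inserting the factor $\xi+\xi'$, and $J_u$ from $\rho_u$ by inserting $\eta+\eta'$. By \eqref{symbol}, the main term is therefore $\lambda\int\rho^j[w]\rho^l[u]\,dr$. Integration in $t$ proves (b).

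For (a) we repeat the argument with $\beta(r')$ in place of $\rho_u^{a',b'}$, with $J_u=0$, and with a kernel on $\R^2$ whose symbol is $\lambda/(\xi+\xi')$.
\end{proof}

We define
\begin{equation*}
\begin{split}
\|w\|_{G^j_\lambda}^2&=\sup_{[\beta]_\lambda\leq1}\lambda\iint\beta(t,x_j)|w|^2\,dxdt,\\
\|F\|_{N^j_\lambda}^2&=\inf_{[\beta]_\lambda\leq1}\lambda^{-1}\iint\frac{|F|^2}{\beta(t,x_j)}\,dxdt,
\end{split}
\end{equation*}
with $0/0=0$. The class $N^j_\lambda$ consists of the functions $F\in L^1_{loc}L^2$ that are localized at $(j,\lambda)$ and satisfy $\|F\|_{N^j_\lambda}<\infty$. Directly from the definitions,
\begin{equation}\label{pair}
\iint|F||w|\leq\|F\|_{N^j_\lambda}\|w\|_{G^j_\lambda},
\end{equation}
and $\|w\|_{G^j_\lambda}^2\leq\cE(w)$ if $w$ is localized at $(j,\lambda)$. The norm $G^j_\lambda$ is translation invariant. Convolution in space with $k$ increases either quantity by a factor of at most $\|k\|_1$. For $N^j_\lambda$ this follows from $|k*F|^2\leq(|k|*\beta)\cdot(|k|*(|F|^2/\beta))$.

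\begin{lemma}\label{source}
If $F\in N^j_\lambda$, then $\|\cI F\|_{V^2}^2+\cE(\cI F)\lesssim\|F\|_{N^j_\lambda}^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{source}]
For a free wave, $\cE(W(t)h)=\|h\|_{L^2}^2$. Hence a $U^2$ atom localized at $(j,\lambda)$ has $G^j_\lambda$ norm at most $1$. The $V^2$ bound follows from this, \eqref{pair}, and (U2). Using \eqref{pair} again,
\begin{equation*}
\cE(\cI F)\leq C\|F\|_{N^j_\lambda}^2+\|F\|_{N^j_\lambda}\,\cE(\cI F)^{1/2}.
\end{equation*}
If $F$ has compact support in time, then $\cE(\cI F)$ is finite and the bound follows. In general we apply this to $\mathbf{1}_{[-R,R]}(t)F$ and let $R\to\infty$.
\end{proof}

A \emph{directional atom}, with direction $j$, is a function
\begin{equation}\label{atom}
\sum_{\mu\in\Lambda}\cI F_\mu,\qquad F_\mu\in N^j_\mu,\qquad\sum_{\mu\in\Lambda}\|F_\mu\|_{N^j_\mu}^2\leq1,
\end{equation}
where $\Lambda$ is either $\{\mu\geq1\}$ or a single dyadic number. The Fourier supports of the terms have bounded overlap. By Lemma \ref{source}, the series converges in $V^2$, and its sum is bounded there by a constant. Our main space $X$ is the atomic Banach space generated by the $U^2$ atoms and the directional atoms. Thus
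\begin{equation}\label{embed}
U^2\hookrightarrow X\hookrightarrow V^2,
\end{equation}
and spatial convolutions with finite measures, such as $K$ and $K^*$, are bounded on $X$.

\begin{lemma}\label{smoothing}
For any coordinate $x_l$ and any $\lambda\geq1$,
\begin{align}
\sum_\nu\|P^l_\nu w\|_{G^l_\nu}^2&\lesssim\|w\|_X^2,\label{sm1}\\
\big[\rho^l[P^l_{\leq\lambda/32}w]\big]_\lambda&\lesssim(\|w\|_X+\|\partial_lw\|_X)^2.\label{sm2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smoothing}]
It suffices to prove \eqref{sm1} for atoms. For $U^2$ atoms we apply \eqref{weight} to each free wave. Let $w$ be as in \eqref{atom} and $w_\mu=\cI F_\mu$. If $j=l$, then $P^l_\nu w_\mu=0$ unless $\mu\approx\nu$, and Lemma \ref{source} applies. If $j\neq l$, we use Plancherel's theorem in $x_j$, on which the weights in $G^l_\nu$ do not depend. This gives
\begin{equation*}
\|P^l_\nu w\|_{G^l_\nu}^2\lesssim\sum_\mu\|P^l_\nu w_\mu\|_{G^l_\nu}^2\leq\sum_\mu\cE(P^l_\nu w_\mu)\lesssim\sum_\mu\|P^l_\nu F_\mu\|_{N^j_\mu}^2.
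\end{equation*}
The weights in $N^j_\mu$ do not depend on $x_l$, so we can sum over $\nu$ by Plancherel's theorem in $x_l$.

For \eqref{sm2}, let $\mathcal{R}(w)$ be the square root of the left-hand side. By \eqref{weight} and Minkowski's inequality, $\mathcal{R}$ is a countably subadditive seminorm. Let $P$ be either $P^l_{\leq1}$ or $P^l_\nu$ with $\nu\geq2$. We claim that
\begin{equation}\label{sm3}
\mathcal{R}(Pw)\lesssim\|w\|_X.
\end{equation}
For a $U^2$ atom, we add the bounds given by Lemma \ref{weights}(b) for its free waves. For a directional atom with $j\neq l$, the density of the sum is at most a constant times the sum of the densities, by Plancherel's theorem in $x_j$. We then use Lemmas \ref{weights}(b) and \ref{source} for each term. If $j=l$, only boundedly many of the functions $Pw_\mu$ are nonzero, and the same two lemmas apply. This proves \eqref{sm3}.

It follows that $\mathcal{R}(P^l_\nu w)\lesssim\nu^{-1}\|\partial_lw\|_X$ for $\nu\geq2$. Summing over $\nu$ and adding \eqref{sm3} with $P=P^l_{\leq1}$ gives \eqref{sm2}.
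\end{proof}

We need two Strichartz norms on $\R\times\R^3$,
\begin{equation*}
\|w\|_{\cS}=\|w\|_{L^4_{t,y}L^2_{x_1}},\qquad\|w\|_{\cL}=\|\langle x_1\rangle^{-1}w\|_{L^{8/3}_{t,y}L^2_{x_1}}.
\end{equation*}
Their duals are denoted by $\cS'$ and $\cL'$. The norms $\cS_\infty$ and $\cL_\infty$ are defined with $L^\infty_{x_1}$ in place of $L^2_{x_1}$. On $\R\times\R^2$ we set $\cS=L^4_{t,y}$.

\begin{lemma}\label{strich}
In both dimensions, $\|w\|_{\cS}\lesssim\|w\|_{U^4}$. On $\R\times\R^3$, $\|w\|_{\cL}\lesssim\|w\|_{U^{8/3}}$. In particular, both norms are controlled by the $V^2$ norm.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{strich}]
It suffices to consider free waves. For $q\geq2$, the operator $e^{it\Delta_y}$ maps $L^{q'}_y$ to $L^q_y$ with norm $\lesssim|t|^{2/q-1}$, also for Hilbert space valued functions. In addition, $\langle x_1\rangle^{-1}e^{it\partial_1^2}\langle x_1\rangle^{-1}$ has norm $\lesssim|t|^{-1/2}$ on $L^2_{x_1}$. The $TT^*$ kernels for $\cS$ and $\cL$ are thus bounded by $C|t|^{-1/2}$ and $C|t|^{-3/4}$. The Hardy--Littlewood--Sobolev inequality completes the proof.
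\end{proof}

The last two lemmas of this section concern the resonant interaction. Its phase at the threshold is
\begin{equation*}
\Phi(\xi,\eta)=1+|\xi+\eta|^2-|\xi|^2-|\eta|^2=1+2\xi\cdot\eta,\qquad\xi,\eta\in\R^2.
\end{equation*}
We say that an inequality with three norms on its right-hand side holds \emph{with one angular derivative} if it holds whenever any one of the norms $\|\cdot\|$ is replaced by $\|\cdot\|+\|\Omega\,\cdot\|$. We use the same expression for two norms. Recall that $\Omega$ commutes with the Fourier transform.

\begin{lemma}\label{geom}
Assume $\mu\in(0,1/2]$ is a real number. Let one of $a_1,a_2,a_3$ be a function on $\R^2\times\R$, and the other two functions on $\R^2$. Then, with one angular derivative,
\begin{equation*}
\iint_{|\Phi|\leq\mu}|a_1(\xi)\,a_2(\eta)\,a_3(\xi+\eta)|\,d\xi d\eta\lesssim\mu^{1/2}|\log\mu|\prod_{i=1}^3\|a_i\|_{L^2},
\end{equation*}
where the additional variable of the first-mentioned function is set equal to $\Phi(\xi,\eta)$.
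\end{lemma}

\begin{proof}[Proof of Lemma \ref{geom}]
Let $r_1=|\xi|^2$, $r_2=|\eta|^2$, and $c=-\xi\cdot\eta=(1-\Phi)/2$. The variable $c$ lies in a subinterval of $[1/4,3/4]$ of length $\mu$. Let
\begin{equation*}
r_3=|\xi+\eta|^2=r_1+r_2-2c,\qquad\delta=r_1r_2-c^2=r_2r_3-(c-r_2)^2.
\end{equation*}
If $\alpha$ is the argument of $\xi$, then $d\xi d\eta=\frac14\delta^{-1/2}dr_1dr_2dcd\alpha$ on each of the two sheets $\pm\det(\xi,\eta)>0$. Varying $\alpha$ rotates $\xi$, $\eta$, and $\xi+\eta$ together.

Let $b_i(r_i)$ be the $L^2$ norm of $a_i$ on the circle of radius $\sqrt{r_i}$, with respect to the angle. For the function carrying the angular derivative we take the $L^\infty$ norm instead, and use the Sobolev inequality on the circle. After integrating in $\alpha$, it remains to show that
\begin{equation}\label{geom1}
\int_{\delta>0}b_1(r_1)b_2(r_2)b_3(r_3)\,d\omega\lesssim\mu^{1/2}|\log\mu|\prod_{i=1}^3\|b_i\|_{L^2},
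\end{equation}
where $d\omega=\delta^{-1/2}dr_1dr_2dc$ and one of the $b_i$ depends also on $c$.

Consider first the region $\ell<\delta\leq2\ell$, with $\ell\geq\mu^2$, and fix $c$. By symmetry we may assume $r_1\geq r_2$, so $r_1\gtrsim(1+\ell)^{1/2}$. For fixed $r_1$, the variable $r_2$ lies in an interval of length $\lesssim\ell(1+\ell)^{-1/2}$. We apply the Cauchy--Schwarz inequality to $b_1\cdot(b_2b_3)$, and use $(r_2,r_3)$ as variables in the second integral. This bounds the integral of $\delta^{-1/2}b_1b_2b_3$ in $r_1,r_2$ by $C(1+\ell)^{-1/4}$ times the product of the $L^2_r$ norms. The sum over $\ell=2^i\mu^2$, $i\geq0$, contributes $|\log\mu|$. The Cauchy--Schwarz inequality in $c$ contributes $\mu^{1/2}$.

It remains to consider $0<\delta\leq\mu^2$, where $r_1r_2\approx1$. We use that $\int q_+^{-1/2}\leq\pi$ for any real quadratic polynomial $q$ with leading coefficient $-1$. If $b_3$ depends on $c$, then on this region
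\begin{equation*}
\int b_1^2b_2^2\,d\omega\lesssim\mu\|b_1\|_{L^2}^2\|b_2\|_{L^2}^2,\qquad\int b_3^2\,d\omega\leq\pi\|b_3\|_{L^2}^2.
\end{equation*}
For the first bound we integrate in $c$ with $r_1,r_2$ fixed. For the second we integrate in $r_1$ with $r_3,c$ fixed. If $b_1$ depends on $c$, then
\begin{equation*}
\int r_1b_1^2\,d\omega\lesssim\mu\|b_1\|_{L^2}^2,\qquad\int r_2b_2^2b_3^2\,d\omega\lesssim\|b_2\|_{L^2}^2\|b_3\|_{L^2}^2.
\end{equation*}
For the first bound we integrate in $r_2$. For the second we integrate in $c$ with $r_2,r_3$ fixed: the integral of $\delta^{-1/2}$ is at most $\pi$, and it is $\lesssim1/r_2$ when $r_2\geq2$, because then $|\partial_c\delta|\geq r_2$. The case of $b_2$ is symmetric. In each case \eqref{geom1} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{trilinear}
Assume $\nu\leq1$, and let $f_1,f_2,h$ be functions on $\R\times\R^2$. Assume that $h$ has Fourier support in $\{|\tau+|\xi|^2+1|\leq2\nu\}$. Then, with one angular derivative,
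\begin{equation*}
\Big|\iint f_1f_2\overline h\,dydt\Big|\lesssim\nu^{1/3}\|f_1\|_{V^2}\|f_2\|_{V^2}\|h\|_{L^2}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{trilinear}]
By Lemma \ref{strich}, the integral is bounded by $C\|f_1\|_{U^4}\|f_2\|_{U^4}\|h\|_{L^2}$. We may therefore assume $\nu\leq\mu_0=1/16$. Applying (U4) in $f_1$ and then in $f_2$, it suffices to prove
\begin{equation}\label{tri1}
\Big|\iint f_1f_2\overline h\Big|\lesssim\nu^{1/2}|\log\nu|^2\,\|f_1\|_{U^2}\|f_2\|_{U^2}\|h\|_{L^2},
\end{equation}
where the norm carrying the angular derivative is based on $\cH^0$.

For real $\mu\in(0,1/2]$ let
\begin{equation*}
\Gamma_\mu(f_1,f_2,h)=\int_\R\iint_{|\Phi|\leq\mu}\widehat f_1(t,\xi)\widehat f_2(t,\eta)\overline{\widehat h(t,\xi+\eta)}\,d\xi d\eta dt.
\end{equation*}
Suppose that two of the functions $f_1,f_2,e^{it}h$ are free waves. The integral in $t$ then evaluates the space-time Fourier transform of the third at modulation $\pm\Phi$. By Lemma \ref{geom},
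\begin{equation}\label{tri2}
|\Gamma_\mu|\lesssim\mu^{1/2}|\log\mu|\cdot\big(L^2_{t,y}\text{ norm of one}\big)\cdot\big(U^2\text{ norms of the other two}\big)
\end{equation}
in this case. The bound extends to $U^2$ atoms, by splitting the time axis according to the two partitions and using the Cauchy--Schwarz inequality. Hence it holds in general.

We now write
\begin{equation*}
\begin{split}
f_1f_2=Q_{\leq\nu}f_1\,Q_{\leq\nu}f_2&+\sum_{\nu<\mu\leq\mu_0}\big(Q_\mu f_1\,Q_{\leq\mu}f_2+Q_{\leq\mu/2}f_1\,Q_\mu f_2\big)\\
&+Q_{>\mu_0}f_1\cdot f_2+Q_{\leq\mu_0}f_1\,Q_{>\mu_0}f_2.
\end{split}
\end{equation*}
If $f_1$, $f_2$, and $e^{it}h$ all have modulation at most $2\mu$ in absolute value, only the frequencies with $|\Phi|\leq6\mu$ contribute to $\iint f_1f_2\overline h$. For the first term we use \eqref{tri2} with $h$ in $L^2$, which gives $\nu^{1/2}|\log\nu|$.

For the other terms we use the bounds $\|e^{it}h\|_{U^2}\lesssim\nu^{1/2}\|h\|_{L^2}$ and $\|Q_\mu f_i\|_{L^2}\lesssim\mu^{-1/2}\|f_i\|_{U^2}$ from (U3). By \eqref{tri2}, with $Q_\mu f_i$ in $L^2$, each term of the sum contributes $\nu^{1/2}|\log\mu|$. The last two terms contribute $\nu^{1/2}$, by the $L^2\times L^4\times L^4$ inequality and Lemma \ref{strich}. This proves \eqref{tri1}.
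\end{proof}

\section{Linear and nonlinear estimates}\label{estim}

For integers $l\geq0$ we define the Banach spaces $X^l$ and $Y^l$ by
\begin{equation*}
\|w\|_{X^l}=\sum_{|\alpha|\leq l}\|\partial^\alpha w\|_X,\qquad\|w\|_{Y^l}=\|w\|_{X^l}+\|\Omega w\|_{X^l}.
\end{equation*}

\begin{lemma}\label{linear}
We have $\|W(t)h\|_{Y^\sigma}\lesssim\|h\|_{\cH^\sigma}$ and $\|\cI F\|_X\lesssim\|F\|_{\cS'}$. On $\R\times\R^3$ we also have $\|\cI F\|_X\lesssim\|F\|_{\cL'}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
Free waves are multiples of $U^2$ atoms, which gives the first bound. The other two follow from (U2), Lemma \ref{strich}, \eqref{embed}, and density.
\end{proof}

We consider next the two resonant terms in \eqref{sys}.

\begin{lemma}\label{threshold}
Let $a$ be a Schwartz function of $x_1$. Let $f,f_1,f_2$ be functions on $\R\times\R^2$, and $v$ a function on $\R\times\R^3$. Then, with one angular derivative,
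\begin{align}
\|\cI(af_1f_2)\|_X&\lesssim\|f_1\|_X\|f_2\|_X,\label{th1}\\
\Big\|\cI\Big(\overline f\int av\,dx_1\Big)\Big\|_X&\lesssim\|f\|_X\|v\|_X.\label{th2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{threshold}]
We normalize the norms on the right-hand sides to be $1$. Let $F=f_1f_2$. By Lemma \ref{strich}, Lemma \ref{trilinear}, and duality,
\begin{equation}\label{th3}
\|F\|_{L^2}\lesssim1,\qquad\|\tQ_{\leq\nu}F\|_{L^2}\lesssim\nu^{1/3}.
\end{equation}
Let $a_\kappa=P^1_\kappa a$, so $\|a_\kappa\|_{L^1}\lesssim1$ and $\|a_\kappa\|_{L^2}\lesssim\kappa^{1/2}$. Lemma \ref{weights}(a), with $\beta$ proportional to $|a_\kappa|$, gives
\begin{equation}\label{th4}
\|\cI(a_\kappa F')\|_X\leq\|a_\kappa F'\|_{N^1_\kappa}\lesssim\kappa^{-1/2}\|F'\|_{L^2}
\end{equation}
for any $F'\in L^2_{t,y}$. With $F'=F$, this handles the sum over $\kappa\geq1$.

For $\kappa<1$ we write $F=\tQ_{\leq16\kappa^2}F+\sum_{\nu\geq32\kappa^2}\tQ_\nu F$. By \eqref{th3} and \eqref{th4}, the first piece contributes $\kappa^{-1/2}\kappa^{2/3}=\kappa^{1/6}$. The function $a_\kappa\tQ_\nu F$ has modulation at least $3\nu/8$ in absolute value, since $\xi_1^2\leq4\kappa^2$ on its Fourier support. By (U2), (U3), and \eqref{th3},
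\begin{equation*}
\sum_{\nu\geq32\kappa^2}\|\cI(a_\kappa\tQ_\nu F)\|_{U^2}\lesssim\sum_{\nu\geq32\kappa^2}\nu^{-1/2}\kappa^{1/2}\nu^{1/3}\lesssim\kappa^{1/6}.
\end{equation*}
Summing over $\kappa<1$ proves \eqref{th1}.

For \eqref{th2} let $g=\int av\,dx_1$. Given $\nu\leq1$, choose $\kappa$ with $\nu/64<\kappa^2\leq\nu/16$, and write $g=g'+g''$ with $g'=\int aP^1_{\leq\kappa}v\,dx_1$. By Lemma \ref{weights}(a) and \eqref{sm1},
\begin{equation*}
\|g''\|_{L^2}\lesssim\sum_{\lambda>\kappa}\big\||a|^{1/2}P^1_\lambda v\big\|_{L^2}\lesssim\kappa^{-1/2}.
\end{equation*}
Since $\|P^1_{\leq\kappa}a\|_{L^2}\lesssim\kappa^{1/2}$, we have $\|g'\|_{L^\infty L^2}\lesssim\kappa^{1/2}$. In $\tQ_{>\nu}g'$ we may replace $v$ by $Q_{>\nu/4}v$, so (U3) gives $\|\tQ_{>\nu}g'\|_{L^2}\lesssim\kappa^{1/2}\nu^{-1/2}$. Using also Bernstein's inequality in time for $g''$, we obtain
\begin{equation}\label{th5}
\|\tQ_{>\nu}g\|_{L^2}\lesssim\nu^{-1/4},\qquad\|\tQ_{\leq\nu}g\|_{L^\infty L^2}\lesssim\nu^{1/4}.
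\end{equation}
If the angular derivative is on $v$, the same bounds hold for $\Omega g$.

By Lemma \ref{strich}, $\overline fg\in L^2_{t,y}$. Let $h$ be a test function as in (U2). The second bound in \eqref{th5} justifies the expansion $g=\tQ_{>1}g+\sum_{\nu\leq1}\tQ_\nu g$ in the integral below. Lemma \ref{trilinear} and the first bound in \eqref{th5} give
\begin{equation*}
\Big|\iint fh\overline g\Big|\lesssim\|fh\|_{L^2}\|\tQ_{>1}g\|_{L^2}+\sum_{\nu\leq1}\nu^{1/3}\nu^{-1/4}\lesssim1.
\end{equation*}
This proves \eqref{th2}.
\end{proof}

The remaining terms in \eqref{sys} are products of functions of two types. A \emph{wall factor} is a function $a(x_1)\psi(t,y)$ with $a$ Schwartz. A \emph{bulk factor} is a function $a(x_1)\psi(t,x)$ with $a\in C^\infty_b$. Complex conjugates of such functions are called factors as well. We call $\psi$ the \emph{amplitude}. The constants $C$ below depend only on $\sigma$ and on a common bound for finitely many seminorms of the coefficients $a$.

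Lemma \ref{strich}, \eqref{embed}, and the Sobolev inequality show that if a factor $\theta$ has amplitude in the unit ball of $X^l$, then $\partial^\alpha\theta$ is bounded
\begin{equation}\label{factor}
\text{in }\cS\text{ if }|\alpha|\leq l,\qquad\text{in }\cS_\infty\text{ if }|\alpha|\leq l-1,\qquad\text{in }L^\infty\text{ if }|\alpha|\leq l-2.
\end{equation}
For a bulk factor, the first two statements also hold with $\cL$ and $\cL_\infty$. The next lemma recovers the lost derivative.

\begin{lemma}\label{first}
Assume $w\in L^\infty_tL^2(\R^3)$, $j\in\{1,2,3\}$, and
\begin{equation*}
\|w\|_{\cS}^2+\sum_\lambda\|P^j_\lambda w\|_{G^j_\lambda}^2\leq1.
\end{equation*}
Let $b=a\theta_2\cdots\theta_k$, where $a\in C_b^\infty$ and the $\theta_i$ are factors with amplitudes in the unit ball of $X^3$.

(a) If $k\geq3$, then $\|\cI(b\partial_jw)\|_X\leq C^k$. If in addition $j\neq1$, then $\|\cI\int Sb\partial_jw\,dx_1\|_X\leq C^k$.

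(b) If $k=2$, $j=1$, $a$ is Schwartz, and $\|w\|_{\cL}\leq1$, then $\|\cI(b\partial_1w)\|_X\leq C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{first}]
For $\lambda\geq2$ we will construct functions $b_\lambda$, with Fourier support in $\{|\xi_j|\leq\lambda/16\}$, such that
\begin{equation}\label{fi1}
|b_\lambda(t,x)|\leq\beta_\lambda(t,x_j),\qquad[\beta_\lambda]_\lambda\leq C^k.
\end{equation}
We then write
\begin{equation}\label{fi2}
b\partial_jw=b\partial_jP^j_{\leq1}w+\sum_{\lambda\geq2}(b-b_\lambda)\partial_jP^j_\lambda w+\sum_{\lambda\geq2}b_\lambda\partial_jP^j_\lambda w.
\end{equation}
The expansion of $b\partial_jw$ over $\lambda$ converges in $L^1_{loc}H^{-1}$, since $b$ and $\nabla b$ are bounded. The function $F_\lambda=b_\lambda\partial_jP^j_\lambda w$ is localized at $(j,\lambda)$, and by \eqref{fi1},
\begin{equation*}
\|F_\lambda\|_{N^j_\lambda}^2\leq[\beta_\lambda]_\lambda\,\lambda^{-1}\iint\beta_\lambda|\partial_jP^j_\lambda w|^2\lesssim C^{2k}\|P^j_\lambda w\|_{G^j_\lambda}^2.
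\end{equation*}
Thus $\sum_\lambda\cI F_\lambda$ is at most $C^k$ times a directional atom. If $j\neq1$, the same is true of $\sum_\lambda\cI\int SF_\lambda\,dx_1$, by the Cauchy--Schwarz inequality in $x_1$. It remains to construct $b_\lambda$ and to estimate the first two terms of \eqref{fi2}.

In case (a), for $i=2,3$ let $\theta_i^\lambda$ be obtained from $\theta_i$ by applying $P^j_{\leq\lambda/32}$ to the amplitude. If $j=1$ and $\theta_i$ is a wall factor, let $\theta_i^\lambda=\theta_i$. Then $|\theta_i^\lambda|^2$ is bounded by a weight $\beta(t,x_j)$ with $[\beta]_\lambda\leq C$. For a wall factor and $j=1$, this follows from Lemma \ref{weights}(a). In the other cases we use the Sobolev inequality in the variables other than $x_j$, and apply \eqref{sm2} to the derivatives of order at most $2$ of the amplitude. Let
\begin{equation*}
b_\lambda=P^j_{\leq\lambda/32}\big(a\,\theta_2^\lambda\theta_3^\lambda\,\theta_4\cdots\theta_k\big).
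\end{equation*}
The other factors are bounded, so \eqref{fi1} holds.

By \eqref{factor}, $\|\theta_i-\theta_i^\lambda\|_{\cS_\infty}\leq C\lambda^{-2}$. Also, $b$ and $\partial_j^2b$ have norm at most $C^k$ in $L^2_{t,y}L^\infty_{x_1}$. To see this, place two factors in $\cS_\infty$, including the differentiated ones, and the others in $L^\infty$. Hence
\begin{equation*}
\|b-b_\lambda\|_{L^2_{t,y}L^\infty_{x_1}}\leq C^k\lambda^{-2}.
\end{equation*}
Since $\|\partial_jP^j_\lambda w\|_{\cS}\lesssim\lambda$, the first two terms of \eqref{fi2} have $\cS'$ norm at most $C^k$. So do their integrals against $S$, and Lemma \ref{linear} applies.

In case (b) let $b_\lambda=P^1_{\leq\lambda/32}b$. Then $|b_\lambda|\leq C\langle x_1\rangle^{-2}$, and \eqref{fi1} follows from Lemma \ref{weights}(a). By \eqref{factor},
\begin{equation*}
\|\langle x_1\rangle^2b\|_{\cS_\infty}+\lambda^2\|\langle x_1\rangle^2(b-b_\lambda)\|_{\cS_\infty}\leq C.
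\end{equation*}
Since $\|\partial_1P^1_\lambda w\|_{\cL}\lesssim\lambda$ and $1/4+3/8=5/8$, the first two terms of \eqref{fi2} are bounded in $\cL'$. We conclude with Lemma \ref{linear}.
\end{proof}

\begin{lemma}\label{multi}
Assume $\sigma\geq4$, and let the $\theta_i$ be factors with amplitudes in the unit ball of $Y^\sigma$.

(a) Let $F=a\prod_{i=1}^k\partial^{\gamma_i}\theta_i$, where $k\geq3$, $a\in C_b^\infty$, $|\gamma_i|\leq1$, and $\sum|\gamma_i|\leq2$. Then
\begin{equation*}
\|\cI F\|_{Y^\sigma}+\Big\|\cI\int SF\,dx_1\Big\|_{Y^\sigma}\leq C^k.
\end{equation*}

(b) Let $F=a\theta_1\partial_1^\gamma\theta_2$, where $a$ is Schwartz and $\gamma\in\{0,1\}$. If at least one of the factors is a bulk factor, then $\|\cI F\|_{Y^\sigma}\leq C$. If both are, then $\|\cI\int F\,dx_1\|_{Y^\sigma}\leq C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{multi}]
We apply $\partial^\alpha\Omega^\iota$ with $|\alpha|\leq\sigma$ and $\iota\in\{0,1\}$. For the integrals in $x_1$, only derivatives in $y$ occur. The commutator of $\Omega$ with $\partial_j$ is zero or, up to sign, a coordinate derivative. Leibniz's rule therefore produces at most $C^k$ terms $a'\omega_1\cdots\omega_k$. Here $\omega_i$ is a factor of the same type as $\theta_i$, with amplitude $\partial^{\alpha_i}\Omega^{\iota_i}\psi_i$, where $\psi_i$ is the amplitude of $\theta_i$ and $\iota_i\leq1$. We call $|\alpha_i|$ the order of $\omega_i$. All orders are at most $\sigma+1$. If the order is at most $\sigma-l$, the amplitude is bounded in $X^l$.

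In case (a) the sum of the orders is at most $\sigma+2$. Suppose first that all orders are at most $\sigma$. The second and third largest are then at most $(\sigma+2)/2\leq\sigma-1$, and the remaining ones are at most $(\sigma+2)/4\leq\sigma-2$. By \eqref{factor}, we can place the highest factor in $\cS$, the next two in $\cS_\infty$, and the rest in $L^\infty$. The product is in $\cS'$, and Lemma \ref{linear} applies.

Suppose next that one factor has order $\sigma+1$. The others then have order at most $1$, so their amplitudes are bounded in $X^3$. The term has the form $b\partial_jw$ of Lemma \ref{first}(a). For a bulk factor, $w$ is a derivative of order $\sigma$ of $\Omega^{\iota_i}\psi_i$, or its conjugate. For a wall factor we include the Schwartz coefficient in $w$, and $j\neq1$. The hypothesis on $w$ holds up to a constant, by \eqref{sm1} and Lemma \ref{strich}. When estimating $\int SF\,dx_1$, at least $\sigma$ of the derivatives on this factor are in $y$, so we can choose $j\neq1$. This proves (a).

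In case (b) the sum of the orders is at most $\sigma+1$. If both orders are at most $\sigma$, the smaller is at most $\sigma-1$. Let $\omega$ be a bulk factor and $\omega'$ the other factor. Then
\begin{equation*}
\|a'\omega\omega'\|_{\cL'}\lesssim\min\big(\|\omega\|_{\cL}\|\omega'\|_{\cS_\infty},\ \|\omega\|_{\cL_\infty}\|\omega'\|_{\cS}\big)\leq C.
\end{equation*}
If both are bulk factors, then also
\begin{equation}\label{mu1}
\Big\|\int a'\omega\omega'\,dx_1\Big\|_{L^{4/3}_{t,y}}\lesssim\|\omega\|_{\cL}\|\omega'\|_{\cL}\leq C.
\end{equation}
Lemma \ref{linear} applies in both cases.

The order $\sigma+1$ occurs only if $\theta_2$ is a bulk factor, $\gamma=1$, and all the derivatives $\partial^\alpha\partial_1$ fall on $\psi_2$. Then $\omega_1$ has order $0$, and the term has the form $b\partial_1w$ of Lemma \ref{first}(b). In the integral $\int F\,dx_1$ we instead integrate by parts once in $x_1$, and use \eqref{mu1}.
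\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{proof}

Let $\mathbf{Y}$ be the product of the spaces $Y^\sigma$ over $\R^2$ and $\R^3$. Let $\mathcal{N}(\mathbf{w})$ denote the right-hand side of \eqref{sys}. By \eqref{embed},
\begin{equation}\label{energy}
\sup_{t\in\R}\|\mathbf{w}(t)\|_{\mathbf{H}}\lesssim\|\mathbf{w}\|_{\mathbf{Y}}.
\end{equation}
We claim that, for $\mathbf{w},\mathbf{w}'$ in a small ball of $\mathbf{Y}$ centered at the origin,
\begin{equation}\label{lip}
\|\cI\mathcal{N}(\mathbf{w})-\cI\mathcal{N}(\mathbf{w}')\|_{\mathbf{Y}}\leq C\big(\|\mathbf{w}\|_{\mathbf{Y}}+\|\mathbf{w}'\|_{\mathbf{Y}}\big)\|\mathbf{w}-\mathbf{w}'\|_{\mathbf{Y}}.
\end{equation}

By \eqref{Bform}, $u=v+(T-1)Kv$ is a sum of two bulk factors, and $z=Sf+u$ contains one additional wall factor. Their amplitudes are controlled by $\|\mathbf{w}\|_{\mathbf{Y}}$, since $K$ is bounded on $Y^\sigma$. Similarly,
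\begin{equation*}
\cI B^*F=\cI F+K^*\cI\big((T-1)F\big),
\end{equation*}
so the operator $B^*$ only changes the coefficient $a$ in Lemma \ref{multi}.

We expand $(1+|z|^2)^{-1}$ in \eqref{QC} in a power series. By \eqref{energy}, the resulting series for $\mathcal{N}(\mathbf{w})$ converges in $L^\infty_tH^{\sigma-1}$. Its part of degree $k\geq2$ is the restriction to the diagonal of a real $k$-linear map $\mathcal{N}_k$. We have
\begin{equation}\label{kbound}
\|\cI\mathcal{N}_k(\mathbf{w}_1,\ldots,\mathbf{w}_k)\|_{\mathbf{Y}}\leq C^k\prod_{i=1}^k\|\mathbf{w}_i\|_{\mathbf{Y}}.
\end{equation}
Indeed, for $k\geq3$, $\mathcal{N}_k$ consists of at most $C^k$ terms of the form in Lemma \ref{multi}(a), with coefficients from a fixed finite set. The terms of $\cQ_1(f,u)$ contain one bulk factor and occur only in the equation for $v$. The terms of $\cQ(u)$ contain two bulk factors. These are covered by Lemma \ref{multi}(b).

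For the two terms containing $\phi$, we apply $\partial^\alpha\Omega^\iota$ and use Leibniz's rule. In each resulting product at least one of the two functions is not differentiated by $\Omega$. The $Y^\sigma$ norm controls one angular derivative of that function, so Lemma \ref{threshold} applies. This proves \eqref{kbound}, and \eqref{lip} follows by summing over $k$.

By Lemma \ref{linear} and \eqref{lip}, if $\|\mathbf{w}_0\|_{\mathbf{H}}<\epsilon$ and $\epsilon$ is small, then the map
\begin{equation*}
\mathbf{w}\mapsto W(t)\mathbf{w}_0+\cI\mathcal{N}(\mathbf{w})
\end{equation*}
is a contraction of a ball of radius $C\epsilon$ in $\mathbf{Y}$. The fixed points satisfy
\begin{equation}\label{fixed}
\|\mathbf{w}\|_{\mathbf{Y}}\lesssim\|\mathbf{w}_0\|_{\mathbf{H}},\qquad\|\mathbf{w}-\mathbf{w}'\|_{\mathbf{Y}}\lesssim\|\mathbf{w}_0-\mathbf{w}_0'\|_{\mathbf{H}}.
\end{equation}
Since $\mathcal{N}(\mathbf{w})\in L^\infty_tH^{\sigma-1}$, the fixed point solves \eqref{sys} and is continuous in $H^{\sigma-1}$. By \eqref{embed} and (U1), $W(-t)\mathbf{w}(t)$ has one-sided limits in $\mathbf{H}$ at every point of $[-\infty,\infty]$. Hence $\mathbf{w}\in C(\R:\mathbf{H})$ and the limits $\mathbf{w}_\pm$ exist. Together with \eqref{energy} and \eqref{fixed}, this proves parts (a) and (b).

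Finally,
\begin{equation*}
\mathbf{w}_\pm-\mathbf{w}_0=\lim_{t\to\pm\infty}W(-t)\,\cI\mathcal{N}(\mathbf{w})(t).
\end{equation*}
By \eqref{energy}, \eqref{lip}, and \eqref{fixed}, the right-hand side is a function of $\mathbf{w}_0$ with Lipschitz constant $C\epsilon\leq1/2$, and it vanishes at $0$. Therefore $\mathbf{w}_0\mapsto\mathbf{w}_\pm$ is bi-Lipschitz. By the contraction principle, the image of the ball of radius $r\leq\epsilon$ contains the ball of radius $r/2$. This proves part (c), and completes the proof of Theorems \ref{Main2} and \ref{Main1}.

\begin{thebibliography}{99}
\bibitem{Ba} Y. Bahri, Asymptotic stability in the energy space for dark solitons of the Landau--Lifshitz equation, Anal. PDE {\bf 9} (2016), 645--697.
\bibitem{Be} I. Bejenaru, A new resolution space for nonlinear Schr\"odinger equations and applications, Preprint (2026), arXiv:2606.13927.
\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer, and D. Tataru, On the 2D Zakharov system with $L^2$ Schr\"odinger data, Nonlinearity {\bf 22} (2009), 1063--1089.
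\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig, and D. Tataru, Global Schr\"odinger maps in dimensions $d\geq2$: small data in the critical Sobolev spaces, Ann. of Math. {\bf 173} (2011), 1443--1506.
\bibitem{Ca} G. Carbou, Stability of static walls for a three-dimensional model of ferromagnetic material, J. Math. Pures Appl. {\bf 93} (2010), 183--203.
\bibitem{CaLa} G. Carbou and S. Labb\'e, Stability for static walls in ferromagnetic nanowires, Discrete Contin. Dyn. Syst. Ser. B {\bf 6} (2006), 273--290.
\bibitem{CoIg} R. C\^ote and R. Ignat, Asymptotic stability of precessing domain walls for the Landau--Lifshitz--Gilbert equation in a nanowire with Dzyaloshinskii--Moriya interaction, Comm. Math. Phys. {\bf 401} (2023), 2901--2957.
\bibitem{Cu} S. Cuccagna, On asymptotic stability in 3D of kinks for the $\phi^4$ model, Trans. Amer. Math. Soc. {\bf 360} (2008), 2581--2614.
\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi, and C. Wang, Generalized Strichartz estimates and scattering for 3D Zakharov system, Comm. Math. Phys. {\bf 331} (2014), 239--259.
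\bibitem{HHK} M. Hadac, S. Herr, and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009), 917--941; Erratum, {\bf 27} (2010), 971--972.
\bibitem{IbMeSh} S. Ibrahim, C. Melcher, and I. Shimizu, Asymptotic stability of Bloch wall for dispersive Landau--Lifshitz equation, Preprint (2026), arXiv:2610.22978.
\bibitem{IfTa} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, Forum Math. Pi {\bf 11} (2023), e29.
\bibitem{IoKe} A. D. Ionescu and C. E. Kenig, Low-regularity Schr\"odinger maps, Differential Integral Equations {\bf 19} (2006), 1271--1300.
\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, Small solutions to nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 10} (1993), 255--288.
\bibitem{KoNi} M. Kobayashi and M. Nitta, Nonrelativistic Nambu--Goldstone modes associated with spontaneously broken space-time and internal symmetries, Phys. Rev. Lett. {\bf 113} (2014), 120403.
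\bibitem{KoTa} H. Koch and D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, Duke Math. J. {\bf 167} (2018), 3207--3313.
\bibitem{LL} L. Landau and E. Lifshitz, On the theory of the dispersion of magnetic permeability in ferromagnetic bodies, Phys. Z. Sowjetunion {\bf 8} (1935), 153--169.
\bibitem{LiWaZh} Z. Li, Z. Wang, and L. Zhao, Asymptotic stability of domain walls for one dimensional Schr\"odinger map with Dzyaloshinskii--Moriya interaction, Preprint (2026), arXiv:2610.10458.
\bibitem{PlVe} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 261--290.
\bibitem{Wi} J. M. Winter, Bloch wall excitation. Application to nuclear resonance in a Bloch wall, Phys. Rev. {\bf 124} (1961), 452--459.
\bibitem{Phi} Asymptotic stability of the planar kink for the two-dimensional $\phi^4$ equation, Preprint (2026), arXiv:2612.23425.
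\end{thebibliography}
\end{document}
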